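# The Ragsdale conjecture fails for maximal pseudoholomorphic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ragsdale conjecture bounds the numbers of even and odd ovals of a real plane curve of degree 2k by 3k(k−1)/2+1. It is false in general, but the known counterexamples are not M-curves. We construct real pseudoholomorphic M-curves that violate either of the two bounds. Our smallest examples have degree 26, and asymptotically we reach 81k²/50 even ovals, or as many odd ovals. The case of algebraic M-curves remains open.

## 1. Introduction

In this paper a *curve* is a smooth closed symplectic surface in ℂP² that is invariant under complex conjugation. Equivalently, it is a nonsingular real pseudoholomorphic curve [Or, Definition 1.3 and the discussion after it]. Nonsingular real algebraic curves are examples.

A curve C of degree d has genus g_d = (d−1)(d−2)/2. Its real part ℝC has at most g_d+1 components, and C is an *M-curve* if equality holds. For d = 2k all components are ovals. An oval is *even* or *odd* according to the parity of the number of ovals surrounding it. Let p and n be the numbers of even and odd ovals. The conjecture of Ragsdale [Ra], in the form given by Petrovsky [Pe], states that

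$$p\le R(k),\qquad n\le R(k),\qquad\text{where } R(k)=\tfrac32k(k-1)+1 .$$

### Previous results

Harnack's M-curves have p = R(k), and Viro [Vi] constructed M-curves with n = R(k).

Itenberg [It] disproved the conjecture with curves having 13k²/8+O(k) even ovals. The constant was improved by Haas and by Itenberg, and for pseudoholomorphic curves by Santos; see [Br] for this history. Brugallé [Br] reached the optimal constant 7/4. None of these counterexamples is an M-curve.

For M-curves the conjecture has remained open [BBR, Introduction]. The main result is positive. Haas [Ha] proved that M-curves obtained by primitive combinatorial patchworking satisfy p ≤ R(k) and n ≤ R(k)+4. For recent work on maximal patchworks in low degree, see [L1, L2]. I know of no earlier M-curve, algebraic or pseudoholomorphic, with p > R(k) or n > R(k).

### The new result

**Theorem.** *For every k ≥ 17 with k ≡ 7 (mod 10), there is a real pseudoholomorphic M-curve of degree 2k with*

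$$p\ \ge\ R(k)+\tfrac{3}{25}(k-7)^2 ,$$

*and there is another whose number n satisfies the same inequality. In degree 26, where R(13) = 235, there are real pseudoholomorphic M-curves with p ≥ 246, and others with n ≥ 246.*

This settles the conjecture for M-curves in the pseudoholomorphic category. I do not prove that these curves are isotopic to algebraic ones. For algebraic curves the theorem has two consequences.

1. No argument that is valid for pseudoholomorphic curves can prove the conjecture for algebraic M-curves, even up to an error o(k²).
2. Either the conjecture fails for algebraic M-curves, or some arrangement of ovals is realized in degree 26 by a pseudoholomorphic curve and by no algebraic curve. Whether such an arrangement exists in any degree is itself an open problem [Or, §2].

### The method

We use an idea of Brugallé, Degtyarev, Itenberg and Mangolte [BDIM, §§3.2, 3.3, 4.2]. They construct a curve with few sheets in a ruled surface over a maximal curve, from combinatorial data on one half of the base. They then transplant it into the plane by deformation to the normal cone.

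We do this along a nodal arrangement S∪P∪W, with four sheets along S, two along P and one along a conic W. Their dessin d'enfant is replaced by an identity between braids on four strands.

The extra ovals come from a local model at the points of S∩P that produces one oval surrounding two others. This model is adapted from the curves in [Br]. Smooth sections of normal bundles are used in a similar way in [Or].

## 2. Two gluing lemmas

Let Γ = ⋃Γᵢ be a union of curves that meet only at real double points. Mark finitely many real points of Γ, including all double points.

Assume that each marked point has a real holomorphic chart (u,v), defined on a neighbourhood of the bidisc |u|,|v| ≤ 1, in which Γ is one coordinate axis or the union of both. Take these charts small and disjoint. Let Γᵢ° be Γᵢ with the open bidiscs removed.

Choose a conjugation-invariant metric that is Euclidean in the charts. For a section y of the normal bundle of Γᵢ, the *graph of λy* is its image under the exponential map. Where Γᵢ = {u=0}, this graph is u = λy(v). A section is *equivariant* if it commutes with conjugation.

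**Lemma 1.** *Suppose that for all small λ > 0 we are given:*

- *a nonsingular conjugation-invariant analytic curve in each chart;*
- *over each Γᵢ°, a collection of μᵢ pairwise disjoint equivariant smooth sections y, bounded in C¹ uniformly in λ.*

*Suppose that near the boundary of each bidisc the local curve agrees with the union of the graphs of the sections λy. Then, for small λ, these pieces form a curve of degree Σ μᵢ deg Γᵢ.*

*Proof.* The compact surfaces Γᵢ° are disjoint. For small λ the graphs are therefore embedded and disjoint, and they avoid the open bidiscs. So the pieces form a smooth invariant surface.

Inside the bidiscs this surface is analytic, hence symplectic. Outside them each graph converges in C¹ to Γᵢ°, so it is symplectic for small λ. The surface lies in a regular neighbourhood of Γ and covers Γᵢ with degree μᵢ, which gives its homology class. ∎

**Lemma 2.** *Let Γᵢ be an M-curve of even degree d, with all its marked points on one oval. At the j-th marked point prescribe the section cⱼz^{kⱼ}, where z is the chart coordinate on Γᵢ, cⱼ ∈ ℝ∖{0} and kⱼ ∈ ℤ. Suppose that Σkⱼ = d². Suppose also that, at the two ends of each real arc between consecutive bidiscs, the prescribed sections point to the same side of the oval. Then they extend to a nowhere zero equivariant smooth section over Γᵢ°.*

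*Proof.* First extend the sections along the real part as a nowhere zero real normal field. The real part of an M-curve divides it into two connected halves. Extend generically over one half, and by conjugation over the other.

The normal bundle has degree d², so the signed number of zeros on Γᵢ° is d²−Σkⱼ = 0. Conjugation reverses the orientations of both base and fibre, so the two halves contribute equally. Hence the obstruction to a nowhere zero extension over one half vanishes. Take such an extension, reflect it, and smooth it equivariantly. ∎

## 3. The arrangement

Let W be a conic whose real part is an ellipse in ℝ². Let S and P be M-curves of even degrees m and q, with real parts in ℝ². Assume that S is algebraic and that P is analytic near S∪W.

We call (S,P,W) *admissible* if the following conditions hold.

**(A1)** The three curves meet transversally in distinct real points, which lie on ℝW and on two ovals S₀ ⊂ ℝS and P₀ ⊂ ℝP. These points are

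$$S\cap P=\{X_1,\dots,X_{mq}\},\quad S\cap W=\{Y_1,\dots,Y_{2m}\},\quad P\cap W=\{Z_1,\dots,Z_{2q}\}.$$

**(A2)** Their cyclic orders are:

- on S₀: X₁, …, X_{mq}, Y₁, …, Y_{2m};
- on P₀: X₁, …, X_{mq}, Z₁, …, Z_{2q};
- on ℝW: Y₁, …, Y_{2m}, Z_{2q}, …, Z₁.

**(A3)** The digons XᵢXᵢ₊₁, YᵢYᵢ₊₁, ZᵢZᵢ₊₁ (indices are not cyclic) and the two triangles X_{mq}Y₁Z₁ and X₁Y_{2m}Z_{2q} are bounded faces of the plane graph S₀∪P₀∪ℝW.

Call the faces in (A3) *shaded*. They may contain other ovals of S and P. Each edge of the graph borders exactly one shaded face, so at each node the shaded faces occupy opposite quadrants. At every node we choose the chart so that these are the quadrants uv > 0.

The two triangles and all X-digons lie on the same side of ℝW. Call the triple *inner* if they lie inside the ellipse, and *outer* otherwise.

**Lemma 3.** *For every even m ≥ 2 and every positive multiple q of m+2, there are both inner and outer admissible triples.*

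*Proof.* Hilbert's construction [Hi] gives an algebraic M-curve S of degree m, with ℝS ⊂ ℝ², whose oval S₀ meets ℝW in 2m points. These points have the same cyclic order on both ovals and span 2m bounded digons, lying alternately inside and outside ℝW. (One starts with a second ellipse. At each step one perturbs S∪W by a product of lines that cross ℝW only along the side of one inner digon.)

Choose a digon Λ inside or outside ℝW, as desired, and number its vertices Y_{2m} and Y₁. We construct P by induction, keeping both triangles in Λ.

At the first step put q = 0, Γ = S∪W and F = Λ, and shade all digons. At later steps put Γ = S∪P∪W and let F be the triangle with vertex Y₁. In either case set q′ = q+m+2. Mark mq′ further points on the side of F that lies in S, and 2q′ on the side that lies in W.

Apply Lemma 1 with one sheet over each component. Use the local curves uv = λ at the nodes. At the new points use u = ±λv, with signs chosen so that the sheet crosses the edge in alternating directions.

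The prescribed sections have simple poles at the nodes and simple zeros at the new points. We have

$$mq'-mq-2m=m^2,\qquad 2q'-2q-2m=4,$$

and both numbers of new points are even. So Lemma 2 provides nowhere zero sections over S° and W°. Over the old curve P take any equivariant extension.

We obtain a curve P′ of degree q′ that meets S∪W exactly at the new points. It has one oval for each shaded face, and one near each oval of S or P other than S₀ and P₀. The total is g_m+2m at the first step, and g_m+g_q+mq+2m+2q−1 at later steps. In both cases this equals g_{q′}+1.

The oval coming from F runs parallel to ∂F and oscillates across its sides in S and W. Its two arcs from the points on S to the points on W cut off the corners Y₁ and Y_{2m} of Λ. These corners are the required triangles, so (S,P′,W) is admissible. ∎

## 4. Local models along S

Fix an admissible triple. In every chart on S we take S = {u=0} and put y = u/λ.

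The four sheets over S are numbered 1, 2, 3, 4, and the two sheets over P are numbered 5, 6. The *state* at a point of S₀ outside the bidiscs is the order of the four real sheets, read towards the shaded side.

### Braids

Let S₊ be the half of S that induces on S₀ the direction given in (A2), and put S₊° = S₊∩S°. The boundary of S₊° passes each marked point along a half-circle |v| = 1, on which arg v changes by −π. Over this half-circle a local model gives a path in the space Conf of ordered 4-tuples of distinct complex numbers.

The real configurations with a given order form a convex set. So paths between real configurations can be composed, up to homotopy, whenever the orders match.

Suppose that the labels in a set I are consecutive in a real configuration. Let T_I be the path that gathers these points into a small cluster and rotates the cluster by −π. It is trivial if |I| = 1. We use the following rule.

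> **(∗)** Take a family of sets that are pairwise nested or disjoint, each consecutive in the initial order. Then the homotopy class of a word in the corresponding T_I^{±1} depends only on the total exponent of each T_I.

To see this, make each cluster much smaller than those containing it. Rotating the clusters independently defines a map from a Euclidean space of angles to Conf. The words are images of lattice paths, and two such paths with the same endpoints are homotopic.

### The models

Put ε = 1/100. A sheet is *small* if it is a real constant with |y| ≤ ε³, and *large* if it is a real constant with |y| ≥ 10. The constants are distinct and are chosen to match the incoming state. Away from the nodes we may also change the sign of u for this purpose.

**Swap (i,j).** Sheets i and j are the roots of y² = v²−ε, and the other sheets are large. The braid is T_{ij}. The two real sheets merge, disappear, and reappear in the opposite order.

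**Jump (i,j | I).** Sheets i and j are the roots of y²−vy+ε = 0, with yᵢ ≈ ε/v and yⱼ ≈ v on |v| = 1. The sheets in I are small, and any remaining sheet is large. The roots satisfy ε/2 < |y| < 2, so they avoid the other sheets. The braid is

$$T_{I\cup\{i,j\}}\;T_{I\cup\{i\}}^{-2}\;T_I .$$

The real sheets i and j disappear on one side of I and reappear on the other. On both sides, i is the one nearer to I.

**Nest, at a point of S∩P.** Take the union of the three conics

$$uv=\varepsilon\lambda\ \ (\text{sheets }1,6),\qquad uv=10\lambda\ \ (\text{sheets }4,5),\qquad y^2-vy+\varepsilon=0\ \ (\text{sheets }2,3).$$

The first two are disjoint. A common point of the first and third would have y = 0, which is impossible. A common point of the second and third has y² = 10−ε, hence |v| > 3. So the three conics are disjoint near the bidisc.

On |v| = 1 we have

$$y_2-y_1\approx\varepsilon^2v^{-3},\qquad y_3-y_1\approx v,\qquad y_4-y_1\approx10\,v^{-1}.$$

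The braid is therefore T₁₂₃₄⁻¹ T₁₂₃² T₁₂⁻⁴. The state is 1234 on both sides.

**Plain node, at a point of S∩P.** Take uv = λ (sheets 1, 6) and uv = 2λ (sheets 4, 5), with sheets 2 and 3 small. The braid is T₁₂₃₄⁻¹ T₂₃. The states on the two sides are 2314 and 3214, in either order.

**Twisted node, at a point of S∩P.** For an even L > 0, take uv = λ (sheets 1, 6) and uv = λ(1+u^L) (sheets 4, 5), with sheets 2 and 3 small. The first two curves are smooth and disjoint because u ≠ 0 on both. For small λ they also avoid sheets 2 and 3.

Near |v| = 1 we have y₁ = 1/v and

$$y_4-y_1=\lambda^Lv^{-L-1}\bigl(1+O(\lambda^L)\bigr).\tag{1}$$

The braid is T₁₂₃₄⁻¹ T₂₃ T₁₄^{−L}. Since L is even, the states are as for a plain node.

**Pole, at a point of S∩W.** Take uv = λ, which joins sheet 4 to the sheet over W, with sheets 1, 2, 3 small. The braid is T₁₂₃₄⁻¹ T₁₂₃. We use this model with the states 1234 and 3214 on the two sides, in either order.

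**Crossing, at Y_{2m}.** Choose the chart so that the triangle X₁Y_{2m}Z_{2q} lies in the quadrant u,v > 0. Take the smooth curve

$$v=\varepsilon\Bigl(\frac1{y+3}-\frac1{y+1}-\frac1{y-1}+\frac1{y-3}\Bigr).\tag{2}$$

It has one sheet over W. Over |v| = 1 it has four nearly constant sheets, close to −3, −1, 1, 3, which we label 2, 3, 1, 4 respectively. The braid is trivial. The shaded side changes, so the state changes from 4132 to 2314.

## 5. The construction

Choose an integer t ≥ 0 such that

$$h:=mq-t-1\ge1,\qquad r:=3m^2-mq+2m+3t-2\ge0.\tag{3}$$

Put

$$a=4h+4,\quad c=2m-1,\quad b=2m^2+2t+c,\quad e=m^2+mq+c,\quad L=q(m+q+2).$$

The numbers a and L are even. The numbers b, c, e and 1+t+r = 2b−e are odd.

Place local models along S₀ in the following order, starting just after Y_{2m} in the state 2314.

| Step | Models | Braid | State afterwards |
|---|---|---|---|
| 1 | twisted node at X₁, then t plain nodes, then r swaps (2,3) | T₁₄^{−L} T₁₂₃₄^{−t−1} T₂₃^{1+t+r} | 3214 |
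| 2 | one jump (2,3 ∣ 1) | T₁₂₃ T₁₂⁻² | 1234 |
| 3 | h nests, at X_{t+2}, …, X_{mq} | T₁₂₃₄^{−h} T₁₂₃^{2h} T₁₂^{−4h} | 1234 |
| 4 | one jump (2,3 ∣ 1) | T₁₂₃ T₁₂⁻² | 3214 |
| 5 | a swaps (1,2) | T₁₂^a | 3214 |
| 6 | b jumps (2,1 ∣ 3) | T₁₂₃^b T₂₃^{−2b} | 1234 |
| 7 | c poles, at Y₁, …, Y_c | T₁₂₃₄^{−c} T₁₂₃^c | 3214 |
| 8 | e jumps (1,4 ∣ 23) | T₁₂₃₄^e T₁₂₃^{−2e} T₂₃^e | 4132 |
| 9 | L swaps (1,4) | T₁₄^L | 4132 |
| 10 | crossing at Y_{2m} | 1 | 2314 |

The parities above give the last column. In particular, the states close up around S₀.

**Proposition 4.** *These models extend to a curve C of degree 4m+2q+2.*

*Proof.* We construct the sections required by Lemma 1.

**The sheets over S.** In the twisted node, temporarily replace (1) by y₄−y₁ = εv^{−L−1}. This changes neither the states nor the braid, and it makes all boundary data over S independent of λ.

Mark one more point Q, between steps 8 and 9, with four real constant sheets as its local model. Lemma 2 gives a nowhere zero equivariant section ξ over S° that equals v^{m²} in the chart at Q and ±1 in the other charts. The signs can be chosen consistently because m² is even. Trivialize the normal bundle by ξ. The braids in the table are unchanged, and Q contributes T₁₂₃₄^{−m²}.

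Join consecutive models along S₀ by real configurations with a fixed order. On the other ovals of S take a constant real configuration. This defines a map ∂S₊° → Conf. We claim that its one nonconstant boundary loop is null-homotopic.

Steps 2–5 involve only the nested sets 12, 123, 1234. The total exponent of T₁₂ there is −4−4h+a = 0. By (∗), we may delete T₁₂ from the word.

Steps 9, 10 and 1 are cyclically consecutive and involve only the sets 14, 23, 1234. The total exponent of T₁₄ there is zero, so we may delete T₁₄ as well.

What remains involves only the nested sets 23, 123, 1234. Their total exponents are

$$\begin{aligned}
T_{23}:&\quad 1+t+r-2b+e=0,\\
T_{123}:&\quad 2+2h+b+c-2e=0,\\
T_{1234}:&\quad -(t+1+h)-c+e-m^2=0 .
\end{aligned}$$

Another application of (∗) proves the claim.

All boundary loops are thus null-homotopic, so the map extends over the planar surface S₊°. Reflect the extension and smooth it equivariantly, keeping the given formulas on collars of ∂S°. This gives four disjoint equivariant sections over S°.

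It remains to restore (1). On the collar at X₁, interpolate between (1) and εv^{−L−1} with a real radial cut-off function. The two expressions have almost the same argument, so the interpolated difference y₄−y₁ never vanishes. Its modulus is at most ε, so y₄ also avoids y₂ and y₃. The resulting sections are bounded in C¹ uniformly in λ.

**The sheets over P.** At each Zᵢ take coordinates with P = {v=0} and use the local curve {uv=λ} ∪ {v=0}. Its first component joins sheet 5 to the sheet over W. Its second component is sheet 6.

The difference of sheets 5 and 6, divided by λ, is now prescribed at every node on P. At X₁ it is u^{L−1}. At each of the other mq−1+2q nodes it is a positive multiple of 1/u. All these exponents are odd, so the difference always points to the shaded side. The exponents add up to

$$(L-1)-(mq-1+2q)=q^2 .$$

By Lemma 2 the difference extends to a nowhere zero equivariant section over P°. Extend sheet 6 equivariantly in any way, and add this section to obtain sheet 5.

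**The sheet over W.** There is only one sheet, so a cut-off extension of the local data suffices.

Lemma 1 now gives the curve C. ∎

## 6. Counting the ovals

Put k = 2m+q+1, so that deg C = 2k.

**Proposition 5.** *The curve C is an M-curve. It has at least*

$$R(k)+2mq-3m^2-2m-4t-1$$

*even ovals if the triple is inner, and at least that many odd ovals if the triple is outer.*

*Proof.* **Colours.** Colour the complement of ℝC in two colours, changing colour across ℝC. There are four sheets along S, two along P and one along W. So, outside a thin neighbourhood of the arrangement, the colour depends only on the side of ℝW. Let white be the colour on the side containing the triangles, and let black be the other colour.

Call an oval *good* if the region adjacent to it from inside is white, and *bad* otherwise. For an inner triple the unbounded region is black, so the good ovals are the even ones. For an outer triple they are the odd ones.

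**The list of ovals.** By an *ij-event* we mean a local model in which the real sheets i and j merge and then reappear. The 23-events are the r swaps in step 1 and the h+2 models in steps 2–4. The 12-events are steps 5 and 6. The 14-events are steps 8 and 9. Between two successive ij-events, sheets i and j form an oval that bounds the thin strip between them.

The ovals of C are as follows.

| | Origin | Number | Bad |
|---|---|---|---|
| (i) | ovals of S and P other than S₀, P₀ | 4g_m+2g_q | 2g_m+g_q |
| (ii) | X-digons | 2(mq−1) | mq−1 |
| (iii) | Y-digons other than Y_cY_{2m} | 2m−2 | m−1 |
| (iv) | Z-digons | 2q−1 | q |
| (v) | between 23-events | r+h+1 | r |
| (vi) | between 12-events | a+b−1 | (b−1)/2 |
| (vii) | between 14-events | e+L−1 | 0 |
| (viii) | remaining arcs | 6 | at most 3 |

We justify the rows in turn.

*Rows (i)–(iv).* Parallel nested ovals are alternately good and bad, which gives (i).

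Each X-digon gives one oval from sheets 4, 5 and one from sheets 1, 6. The first faces the white interior of the digon and is good. The second surrounds it and is adjacent to it along P, so it is bad. This gives (ii).

Each digon in (iii) and (iv) gives one oval, which is good exactly when the digon lies on the white side of ℝW. Successive digons lie on opposite sides, and Y₁Y₂ and Z₁Z₂ lie on the black side.

*Rows (v)–(vii).* Four real sheets leave three gaps between them. On the white side of ℝW the gaps are black, white, black. On the black side they are white, black, white.

The ovals in (v) lie on the white side. The first r occur in the state 2314 or 3214. They occupy an outer gap and are bad. The other h+1 occur in the state 1234 and are good.

The ovals in (vi) also lie on the white side. Those that follow a swap occur in the state 3124 or 3214 and are good. The other b−1 occur alternately in the states 1234 and 3214, so half of them are bad.

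The ovals in (vii) lie along the edge Y_cY_{2m}, which is on the black side. They occur in the states 4132, 3214 and 1432. They always occupy an outer gap, so all of them are good.

*Row (viii).* Write i⁻ and i⁺ for the real arcs of sheet i that enter and leave the crossing at Y_{2m}. Their other ends are as follows:

- 1⁻ and 4⁻ start at the last 14-event;
- 2⁻ starts at the last 12-event;
- 3⁻ starts at the last 23-event;
- 1⁺ and 4⁺ end at X₁;
- 2⁺ and 3⁺ end at the first 23-event.

Write w⁻ and w⁺ for the arcs over the edges Y_cY_{2m} and Y_{2m}Z_{2q} of ℝW. As y increases, the five real branches of (2) make the connections

$$w^-\!\leftrightarrow2^-,\qquad 2^+\!\leftrightarrow3^+,\qquad 3^-\!\leftrightarrow1^+,\qquad 1^-\!\leftrightarrow4^-,\qquad 4^+\!\leftrightarrow w^+ .$$

The remaining arcs therefore close up into six ovals.

1. Sheets 4 and 5 and the sheet over W, around the triangle X_{mq}Y₁Z₁.
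2. The arcs 4⁺, w⁺ and sheet 5, around the triangle X₁Y_{2m}Z_{2q}.
3. The arcs 1⁻ and 4⁻.
4. The arcs 2⁺ and 3⁺.
5. The arc 2⁻; then sheet 1 from the last 12-event to the first 14-event; then sheet 4 back to Y_c; then w⁻.
6. The arc 3⁻; then sheet 2 from the last 23-event to the first 12-event; then sheet 1 back to X_{mq}; then sheet 6 past all the Zᵢ to X₁; then 1⁺.

The first two bound white triangles and are good. The third is good for the same reason as the ovals in (vii).

**The totals.** Put s = 2m+q = k−1. Rows (v) and (vi) together contain 5m²+4mq+4m−4 ovals, and row (vii) contains (m+q)²+2m+2q−2. Adding all rows gives

$$2s^2+s+1=g_{2k}+1 .$$

Hence C is an M-curve.

Adding the last column shows that the number of bad ovals is at most

$$\tfrac12q(q-1)+5m^2+m+4t+1 .$$

On the other hand,

$$g_{2k}+1-R(k)=\tfrac12s(s-1)=\tfrac12q(q-1)+2m^2+2mq-m .$$

Subtracting, the number of good ovals exceeds R(k) by at least 2mq−3m²−2m−4t−1. ∎

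## 7. Proof of the Theorem

Lemma 3 provides both inner and outer triples for each of the following choices.

**Degree 26.** Take m = 2, q = 8 and t = 1. Then h = 14 and r = 1, so (3) holds, and k = 13. Proposition 5 gives M-curves with 301 ovals, of which at least 235+11 = 246 are even, respectively odd.

**The infinite family.** For even m ≥ 2 take q = 3m+6 and t = ⌈(4m+2)/3⌉. Then h ≥ 1 and r = 3t−4m−2 ≥ 0, so (3) holds. We have k = 5m+7, which runs through all k ≥ 17 with k ≡ 7 (mod 10). Since t ≤ (4m+4)/3, the excess in Proposition 5 is

$$3m^2+10m-4t-1\ \ge\ 3m^2+\frac{14m-19}{3}\ >\ 3m^2=\frac{3}{25}(k-7)^2 .\qquad∎$$

**Remark.** The construction uses freedom that algebraic curves do not have. Lemma 2 prescribes zeros and poles subject only to a degree condition, whereas algebraic sections must also satisfy Abel's theorem. Moreover, near X₁ a cut-off enlarges the distance between sheets 1 and 4 from order λ^{L+1} to order λ. I do not know whether algebraic curves realize the same arrangements of ovals.
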